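# ASPHERICAL MANIFOLDS THAT DOMINATE ONE ANOTHER

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f: M \to M$ be a degree one map of a closed oriented manifold. H. Hopf asked whether $f$ must be a homotopy equivalence. We show that this fails even for aspherical manifolds. In fact, in each dimension $n \geq 4$ there are infinitely many closed smooth aspherical manifolds, no two of them homotopy equivalent, such that each maps to each with degree one.

## 1. INTRODUCTION

Finitely generated residually finite groups are Hopfian, by a theorem of Malcev. R. Hirshon [Hi] extended this to endomorphisms that are nearly surjective:

**Theorem 1** (Hirshon). *Suppose that $G$ is finitely generated and residually finite, and that $\phi: G \to G$ has image of finite index. Then $\phi$ is injective on some $\phi^m(G)$. If $G$ has no torsion, then $\phi$ itself is injective.*

D. Wise [W] showed that the hypothesis on the index cannot be dropped. He also asked what happens when residual finiteness is replaced by word-hyperbolicity. In that case every endomorphism is eventually injective, by the work of Sela [Se] and Reinfeldt and Weidmann [RW].

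We are concerned with another geometric hypothesis, the one from which the subject arose. A self-map of nonzero degree of a closed oriented manifold induces an endomorphism of $\pi_1$ whose image has finite index, and this endomorphism is onto when the degree is one. Hopf asked whether every degree one self-map is a homotopy equivalence [K, Problem 5.26]. The aspherical case of his question is a question about groups:

**Problem 1.** *Let $M$ be a closed oriented aspherical manifold. Is every degree one map $M \to M$ a homotopy equivalence?*

The answer is yes when $\pi_1M$ is Hopfian. This covers residually finite groups, and hence all manifolds of dimension at most three. It also covers hyperbolic groups and circle bundles over aspherical manifolds with hyperbolic fundamental group [N1]. See [Ha] for related results on manifolds that are not aspherical. Mess [Me] found aspherical manifolds whose groups are not residually finite, but [N2] records that no non-Hopfian example was known. Neofytidis [N1, Problem 1.2] asked more generally whether every self-map of nonzero degree of an aspherical manifold is homotopic to a covering or is a homotopy equivalence. A positive answer to problem 1 would make degree one domination a partial order on the homotopy types of aspherical manifolds, in keeping with Gromov's proposal to order manifolds by domination (see [CT]).

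We show that the answer to problem 1 is no in every dimension $n \geq 4$, and that domination is very far from being a partial order. Theorem 2 in section 4 gives closed smooth aspherical $n$-manifolds $M_0, M_1, \dots$ with pairwise non-isomorphic fundamental groups. For all $k$ and $l$, equal or not, there is a degree one map $M_k \to M_l$ which is not $\pi_1$-injective, although it is a homology isomorphism for all local coefficients.

The plan is as follows. We first embed an arbitrary aspherical 2-complex in an aspherical 5-manifold which fibers over the circle. We then take a quotient of the fiber group by an acyclic normal subgroup which the monodromy carries properly into itself. An acyclic kernel preserves both Poincaré duality and the fundamental class.

Several ideas are borrowed. The 5-manifold comes from Davis's reflection trick [D], and its map to the circle is modelled on [BB] and [JNW]. Passing to acyclic quotients by changing the vertex links of a cube complex is due to Leary [L]. His groups $G_L(S)$, for $S$ a half-line, are proper quotients of themselves, but they are not finitely presented. We use a relation of Baumslag [B] to make infinitely many relations follow from one. Our surgery is an explicit plus construction, performed by the exchange of dots and zeros familiar from Akbulut's corks [GS]. Corks were combined with the reflection trick, for a different purpose, in [DHHRS].

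Our method does not reach the following variation on problem 1:

**Problem 2.** *Can a closed oriented aspherical manifold have a $\pi_1$-surjective self-map of degree at least two?*

## 2. THE FIBRATION

We first develop the construction for a general 2-complex. We work in the piecewise linear category, and recall that PL 4-manifolds are smoothable. A simplex is identified with its set of vertices. We will use the following elementary fact: if two flag complexes meet in a subcomplex which is full in both, then their union is flag, and each is full in the union.

The first lemma supplies the pattern of mirrors for the reflection trick.

**Lemma 1.** *Let $L$ be a finite flag complex which is a union of triangles. Then $L$ is a full subcomplex of a finite flag complex $J$ with the following properties. Here $S$ is the set of vertices outside $L$, and $\Lambda$ is the full subcomplex on $S$.*

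1. *The link in $J$ of each vertex $v \in L$ is a suspension $\{v^-, v^+\} * \Sigma_v$ of a 3-sphere $\Sigma_v$. The vertices $v^\pm$ lie in $S$ and are all distinct.*
2. *For each nonempty simplex $\tau$ of $\Lambda$, the complex $L_\tau = \{\sigma \in L : \sigma \cup \tau \in J\}$ is contractible.*
3. *The 5-manifold $J - \Lambda$ is orientable.*

*Moreover, $\Sigma_v$ contains an oriented regular neighborhood $T_v$ of the graph $Lk(v,L)$, and the orientation preserving embeddings $T_v \to \Sigma_v \cong S^3$ may be prescribed arbitrarily.*

*Proof.* We build $J$ in three stages. For each vertex $v$ of $L$, let $I_v$ be an oriented path with vertices $v^-, v, v^+$. Let $J_0$ be the union of the joins $I_u * I_v * I_w$ over the triangles $uvw$ of $L$. This is a flag complex.

Let $e = vw$ be an edge of $L$. The vertices $u$ of $Lk(e,L)$ are pairwise non-adjacent. Order them cyclically. Connect the terminal vertex of each $I_u$ to the initial vertex of the next by a path of length two through a new vertex. This gives an oriented circle $\Sigma_e$ of length at least four. Attach $I_v * I_w * \Sigma_e$ to $J_0$ along the full subcomplex $I_v * I_w * \bigsqcup_u I_u$. Doing this for every edge gives a flag complex $J_1$.

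The link of $v$ in $J_1$ is $\{v^-, v^+\} * T_v$, where
$$T_v = \bigcup_{w \in Lk(v,L)} I_w * \Sigma_{vw}.$$
We check that $T_v$ is a 3-manifold by listing its vertex links.

- The link of $w$ is the 2-sphere $\{w^-, w^+\} * \Sigma_{vw}$.
- The link of a new vertex of $\Sigma_{vw}$ is the suspension of $I_w$, which is a disc.
- The link of $w^\pm$ is the disc $w * \Sigma_{vw}$, with a cone attached along each of the disjoint boundary arcs $I_u$. This is again a disc.

A simplex of $T_v$ with no vertex in $L$ lies in a triangle $\{w^\pm, u^\pm, z\}$, where $z$ is a new vertex of $\Sigma_{vw}$. Such a triangle lies in only one tetrahedron. Hence $\partial T_v$ is the full subcomplex on the vertices outside $L$, and $T_v$ is a regular neighborhood of $Lk(v,L)$ [RS, Theorem 3.11]. Orient each ball $I_w * \Sigma_{vw}$ as a join. Two of these balls share tetrahedra only in some $I_w * I_u$. Their orientations agree there, because interchanging two edges is an even permutation. So $T_v$ is oriented.

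Now choose any orientation preserving embedding of $T_v$ in $S^3$, and let $C_v$ be the closure of the complement. Extend the triangulation of $\partial T_v$ over $C_v$. Then star each simplex not in $\partial T_v$ at an interior point, in order of decreasing dimension. A simplex of the result is given by a chain of starred simplices together with a simplex of $\partial T_v$ lying in all of them. Since $\partial T_v$ is flag, $C_v$ is now flag and contains $\partial T_v$ as a full subcomplex. Attach $I_v * C_v$ to $J_1$ along the full subcomplex $I_v * \partial T_v$. Doing this for every $v$ gives a flag complex $J$, and (1) holds with $\Sigma_v = T_v \cup C_v$.

Since $J$ is flag, $L_\tau$ is spanned by the vertices of $L$ that are adjacent to every vertex of $\tau$. If $\tau$ contains an interior vertex of some $C_v$, then $L_\tau = v$. If not, but $\tau$ contains a new vertex of some $\Sigma_e$, then $L_\tau = e$. In the remaining case $\tau$ consists of one of $v^\pm$ for each $v$ in a simplex $\sigma$ of $L$, and $L_\tau$ is the star of $\sigma$. This proves (2).

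Finally, $J - \Lambda$ is covered by the interiors of the balls $I_v * \Sigma_v$. Their join orientations agree on the overlaps $I_v * I_w * \Sigma_{vw}$, as before. This proves (3). ☐

Assume from now on that $L$ is connected. Let $\vartheta: L \to \mathbb{R}/\mathbb{Z}$ be a PL map which vanishes at the base vertex and induces a surjection $\theta$ from $P = \pi_1L$ to $\mathbb{Z}$. Fix $t \in P$ with $\theta(t) = 1$.

For $x \in L$, let $x_v$ be its barycentric coordinates and let $\sigma(x) = \{v : x_v > 0\}$. For $y \in [-1,1]^S$, let $\tau(y) = \{s : |y_s| < 1\}$. Define
$$Y = \{(x,y) \in L \times [-1,1]^S : \sigma(x) \cup \tau(y) \text{ is a simplex of } J\}.$$
We identify $L$ with $L \times \{(1, \dots, 1)\} \subset Y$.

Since $v^-$ and $v^+$ are not adjacent, the point $(y_{v^-}, y_{v^+})$ always lies on the boundary of the square. Let $\alpha_v \in \mathbb{R}/\mathbb{Z}$ be its position, measured by normalized arc length from the corner $(1,1)$. Define
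$$h: Y \to \mathbb{R}/\mathbb{Z}, \qquad h(x,y) = \vartheta(x) + \sum_v \alpha_v.$$

**Lemma 2.** *The space $Y$ is a closed connected orientable 5-manifold. It carries a flow $\Psi_z$ by PL homeomorphisms which preserves $x$ and satisfies $h \circ \Psi_z = h + z$. Thus $h$ is a fibration, and its fiber $M = h^{-1}(0)$ is a closed connected orientable PL 4-manifold.*

*Proof.* The space $Y$ is a union of cells $\sigma \times c$, where $c$ is a face of the cube. If $\tau$ is the set of coordinates that vary on $c$, then the link of this cell is the link of $\sigma \cup \tau$ in $J$. It is a sphere of the correct dimension by lemma 1(1), since $\sigma$ is nonempty. So $Y$ is a closed 5-manifold.

The group $E = \{\pm 1\}^S$ acts on $Y$ by changing signs. A fundamental domain is $Q = \{y_s \geq 0 \text{ for all } s\}$, with mirrors $Q_s = Q \cap \{y_s = 0\}$. Pushing coordinates to $1$ deformation retracts $Q$ to $L$, and each face $Q_\tau = \bigcap_{s \in \tau} Q_s$ to a copy of $L_\tau$. In particular $Q$ is connected and every mirror is nonempty, so $Y$ is connected.

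Send $(x,y)$ to the point of $J$ whose coordinates are proportional to the numbers $x_v$ and $(1-y_s)/y_s$. This identifies the complement of the mirrors in $Q$ with $J - \Lambda$. Orient $Q$ accordingly, and orient each translate $\epsilon Q$ with the sign $\prod \epsilon_s$. This orients $Y$.

Let $\Psi_z$ replace each $\alpha_v$ by $\alpha_v + z x_v$, leaving all other coordinates fixed. When $x_v > 0$, lemma 1(1) says that membership in $Y$ does not depend on $\alpha_v$. So $\Psi_z$ preserves $Y$. It increases $h$ by $z$, because $\sum x_v = 1$. Hence $Y$ is the mapping torus of $\Psi_1|_M$. Since $\theta$ is onto, $M$ is connected.

The open set $\{x_v > 0\}$ is the product of the $\alpha_v$ circle with $U_v = \{x_v > 0,\ \alpha_v = 0\}$. The links of cells of $U_v$ are links in $\Sigma_v$, so $U_v$ is a 4-manifold. In this product $M$ is the graph of a PL function on $U_v$. So $M$ is a PL 4-manifold, and it is orientable because it is two-sided. ☐

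The proof also gives a local picture of $M$. Use the coordinates $x_w$, for $w \neq v$, and $1 - y_s$. Then $M \cap \{x_v > 0\}$, near $y = (1,\dots,1)$, is identified with an open subset of the cone on $\Sigma_v$. If $K \subset L$ is a subcomplex containing $v$ on which $\vartheta = 0$, then $K \subset M$, and $K$ appears in this chart as the cone on $Lk(v,K)$.

Let $\Gamma = \pi_1Y$, let $A = \pi_1M = Kernel(h_*)$, and let $\Pi = Kernel(\theta)$. For each integer $j$, the map $\Psi_j$ is an orientation preserving homeomorphism of $M$. Up to inner automorphisms of $A$, it induces $g \mapsto t^{-j} g t^j$.

## 3. THE QUOTIENTS

A group is *acyclic* if it has the integral homology of a point. A map is *acyclic* if it is a homology isomorphism for every local coefficient system on its target.

The next lemma lets us impose relations on $A$ by imposing them on $\Pi$. Note that $N$ is not required to be normal in $P$.

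**Lemma 3.** *Suppose that $L$ is aspherical. Then $M$ is aspherical and $\Pi \to A$ is injective. Let $N$ be a normal subgroup of $\Pi$, let $R$ be its normal closure in $A$, and let $G = A/R$.*

1. *The group $G$ acts on a finite dimensional CAT(0) cube complex, freely away from the vertices. The image of $\Pi$ is a copy of $\Pi/N$, and it is the stabilizer of a vertex. Vertices in the other orbits have stabilizers isomorphic to $\Pi$.*
2. *If $N$ is acyclic, then $R$ is acyclic.*

*Proof.* We first recall the reflection trick [D, §9.1, §11.1]. The nerve of the mirrors of $Q$ is $\Lambda$, and every nonempty face $Q_\tau$ is contractible by lemma 1(2). Therefore the lifts of the mirrors to the universal cover $\tilde Q$ have as their nerve a regular covering $\tilde\Lambda \to \Lambda$ with group $P$. Any covering of a flag complex is flag.

Let $W$ be the right-angled Coxeter group of $\tilde\Lambda$, and glue copies of $\tilde Q$ indexed by $W$ along their mirrors. The result is contractible, because $\tilde Q$ and its faces are contractible. The group $W \rtimes P$ acts on it. The kernel of the natural map $W \rtimes P \to E$ acts freely, with quotient $Y$. So $Y$ and $M$ are aspherical, $\Gamma$ is this kernel, and $P \subset \Gamma$.

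The group $W \rtimes P$ also acts on the Davis complex $X$ of $W$. This is a CAT(0) cube complex with vertex set $W$, and all of its vertex links are copies of $\tilde\Lambda$. Since $P$ permutes the simplices of $\tilde\Lambda$ freely, the stabilizer of a cube of positive dimension is conjugate to a finite special subgroup of $W$. Such a subgroup injects into $E$. Thus $\Gamma$ acts freely away from the vertices.

The stabilizer in $\Gamma$ of a vertex $w$ is $wPw^{-1}$. This is the fundamental group of a translate $\epsilon L$, on which $h$ differs from $\vartheta$ by a constant. So the vertex stabilizers in $A$ are copies of $\Pi$, and the stabilizer of the base vertex is $\Pi$ itself.

Consider the complex of groups associated to the action of $A$ on $X$. Its fundamental group is $A$, and its only nontrivial local groups are at vertices. Replace the group $\Pi$ at the base vertex by $\Pi/N$, and replace the twisting elements in $\Pi$ by their images. This gives a new complex of groups, whose fundamental group is $A/R$ by the standard presentation [BH, III.C.3]. Its local development at the base vertex is the cone on $N \backslash \tilde\Lambda$. This link is a covering of $\Lambda$, so it is flag. The other local developments are unchanged.

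A nonpositively curved complex of groups with finitely many shapes of cells is developable, and its universal development is CAT(0) [BH, III.C.4.17]. Hence the new local groups inject into $G$, and the development, which is $R \backslash X$, is CAT(0). This proves (1).

It follows that every cell stabilizer for the action of $R$ on $X$ is trivial or conjugate to $N$. If $N$ is acyclic, the equivariant homology spectral sequence [Br, VII.7] gives $H_*(R) = H_*(R \backslash X)$. Since $R \backslash X$ is contractible, this proves (2). ☐

We will use the next two lemmas to realize such quotients by 4-manifolds. Write $[x,y] = xyx^{-1}y^{-1}$. Let $g$ be a basis element of a free group, and let $\langle\langle g \rangle\rangle$ be its normal closure. Call a word *perfect for $g$* if it is conjugate to $g^{-1}$ times an element of the commutator subgroup of $\langle\langle g \rangle\rangle$.

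Consider a regular cover of a presentation complex in which $g$ lifts to loops. Words in the commutator subgroup of $\langle\langle g \rangle\rangle$ lift to null-homologous cycles in the 1-skeleton. Therefore:

$(*)$ *In such a cover, a 2-cell whose relator is perfect for $g$ has as its cellular boundary a translate of $-g$.*

**Lemma 4.** *Let $r$ be a word in $g, b_1, \dots, b_k$ which is perfect for $g$. There is an orientable 4-dimensional handlebody $V$ with one 0-handle, 1-handles $g, b_1, \dots, b_k$, and one 2-handle attached along a curve representing $r$, with the following property. There is a compact orientable 4-manifold $V^*$ with $\partial V^* = \partial V$, and an acyclic map $V \to V^*$ which is the identity on the boundary and induces the quotient $\pi_1V \to \pi_1V/\langle\langle g \rangle\rangle$.*

*Proof.* After conjugating, write $r = g^{-1}\prod_i [x_i, y_i]$, where the $x_i$ and $y_i$ are conjugates of $g$. Start with an unlink $g \cup b$ in $S^3$, where $b = b_1 \cup \dots \cup b_k$. Add a meridian $r_0$ of $g$, oriented to represent $g^{-1}$.

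For each $i$, run two arcs from a point of $r_0$ to $g$, so that the corresponding based meridians of $g$ are $x_i$ and $y_i$. Thicken these pairs of arcs to disjoint balls. Each ball meets the link in a trivial braid, in which strands 1 and 2 belong to $g$ and strand 3 belongs to $r_0$. Replace it by the pure braid $\beta_i$ in which strands 1 and 2 stay fixed and strand 3 travels around $[x_i, y_i]$. This turns $r_0$ into a knot which represents $r$ in the complement of $g \cup b$. We denote this knot by $r$ as well.

Deleting strands 1 and 2 makes $\beta_i$ trivial, so $r \cup b$ is an unlink.

The pure braid group on three strands has standard generators $A_{12}, A_{13}, A_{23}$, and their product is central. So the group becomes abelian when $A_{12}$ is killed. Since $\beta_i$ is a commutator, it is a product of conjugates of $A_{12}^{\pm 1}$, and it can be undone by crossing changes between strands 1 and 2. Thus crossing changes of $g$ with itself restore the original link, in which $g$ is a meridian of $r_0$. It follows that $g$ is freely homotopic in $S^3 - (r \cup b)$ to a meridian of $r$.

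We use the dotted circle notation for 1-handles [GS, §5.4]. Define $V$ by putting dots on $g \cup b$ and framing $0$ on $r$. Define $V^*$ by putting dots on $r \cup b$ and framing $0$ on $g$. Both boundaries are the result of $0$-surgery on the whole link. The 2-handle of $V^*$ is attached along a conjugate of a basis element, so $V^*$ is homotopy equivalent to a bouquet of $k$ circles.

Both $\pi_1V^*$ and $\pi_1V/\langle\langle g \rangle\rangle$ are obtained from the group of the link by killing the meridians of $g$ and $r$, so both equal $\pi_1(S^3 - b)$. The group of the link surjects onto $\pi_1\partial V$, so this identification is compatible with the inclusions of the boundary. As $V^*$ is aspherical, the identity of $\partial V$ extends to a map $V \to V^*$ inducing the required quotient.

By $(*)$, the cover of $V$ corresponding to $\langle\langle g \rangle\rangle$ has the homology of a tree. So the map is a homology isomorphism with coefficients in $\mathbb{Z}[\pi_1V^*]$, and hence with all coefficients. ☐

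By the *spine* of such a handlebody we mean the presentation complex whose relator is the possibly unreduced word read along the attaching circle.

**Lemma 5.** *Let $V$ be as in lemma 4, with the 2-handle running over every 1-handle. Suppose that its spine $K$ is a subcomplex of $L$, and that $\vartheta = 0$ on $K$. Then the embeddings of the $T_v$, for $v \in K$, can be chosen so that $K$ has arbitrarily thin neighborhoods in $M$ which are copies of $V$, with handles corresponding to the cells of $K$.*

*Proof.* Let $T \subset T_v$ be a regular neighborhood of a subgraph of $Lk(v,L)$. Any orientation preserving embedding of $T$ in $S^3$ extends to $T_v$, because $T_v$ is oriented and is obtained from $T$ by adding 0-handles, 1-handles and a collar.

Let $o$ be the 0-cell of $K$. For any other vertex $v$ of $K$, the graph $Lk(v,K)$ is homeomorphic to the suspension of a finite set. Choose the embedding of $T_v$ so that this graph sits in $S^3$ as the suspension of a finite subset of $S^2$. By the local picture after lemma 2, away from $o$ the pair $(M,K)$ is then locally the product of $\mathbb{R}$ with the cone on such a subset. In particular the open 2-cell of $K$ is locally flat.

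Choose any embedding of $T_o$ for the moment. Let $B$ be a small cone neighborhood of $o$ in $M$, so that $\partial B = \Sigma_o$. Outside $B$, thicken the 1-cells of $K$ to 1-handles, and thicken what remains of the 2-cell to a 2-handle. Let $V_1$ be the union of these handles. It meets $\partial B$ in a regular neighborhood $T \subset T_o$ of $Lk(o,K)$, which consists of the feet of the 1-handles and tubes joining them.

The set $V_1$ lies in the part of $M$ where $x \neq o$, and near $L$ this part does not depend on the embedding of $T_o$. So changing that embedding just reattaches the ball $B$ to $V_1$ along $T$.

Identify the union of $B$ and the 1-handles with the union of the 0-handle and 1-handles of $V$. Do this so that the strands of the two attaching circles on each 1-handle correspond, letter by letter. This is possible because both manifolds are orientable and the two circles read the same word. Keeping the feet fixed, re-embed the tubes of $T$ along the remaining arcs of the attaching circle of $V$, and twist one tube to correct the framing. Extend this embedding to $T_o$. With this choice $B \cup V_1$ is a copy of $V$. ☐

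We will use the last lemma to tell our groups apart. Call two elements of infinite order *related* if they have conjugate nonzero powers. Call an element $g$ of infinite order *triadic* if $g^l$ is conjugate to $g^{l'}$ for nonzero integers $l, l'$ with different 3-adic valuations. This property depends only on the class of $g$ under relatedness. Let $\nu(H)$ denote the number of triadic classes in a group $H$.

**Lemma 6.**

1. *Suppose that $H$ acts on a finite dimensional CAT(0) cube complex, freely away from the vertices. Then $\nu(H) = \sum \nu(H_x)$, where $x$ ranges over representatives of the vertex orbits.*
2. *Let $H^* = \langle H, s \mid sus^{-1} = u' \rangle$, where $u$ and $u'$ are both trivial or both of infinite order. An element acting hyperbolically on the Bass–Serre tree is neither triadic nor related to an element of $H$. The inclusion $H \to H^*$ induces a bijection of triadic classes in each of these cases:*
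   - *(a) $u = u' = 1$;*
   - *(b) $u' = u^2$;*
   - *(c) in $H$, the element $u'$ is neither triadic nor related to $u$.*

   *If instead (d) $u = g^2$ and $u' = g^3$, where $g$ is not triadic in $H$, then the triadic classes of $H$ remain distinct, and the class of $g$ is the only new one.*

*Proof.* Isometries of these complexes are semisimple [Bri], and the translation length of $g^l$ is $|l|$ times that of $g$. So triadic elements are elliptic. In (1), the fixed set of a nontrivial elliptic element is convex and consists of vertices, so it is a single vertex. An elliptic element of infinite order therefore shares this vertex with all of its nonzero powers. Any conjugation between powers of two such elements carries one vertex to the other, and (1) follows.

Translation lengths also give the first assertion of (2), so we need only consider elements of $H$. By the normal form theorem, two elements of $H$ are conjugate in $H^*$ exactly when they are joined by a chain of conjugations in $H$ and exchanges $u^l \leftrightarrow u'^{\,l}$. Hence only the classes of $u$ and $u'$ are affected. They are the same class in cases (b) and (d). In case (c) they merge, and that of $u'$ is not triadic. This settles (a) and (d). In (b) and (c) it remains to show that if $u$ is not triadic in $H$, then it is not triadic in $H^*$.

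Let $val$ denote the 3-adic valuation. A class is not triadic exactly when it carries a conjugation invariant integer function $\lambda$ with $\lambda(g^l) = \lambda(g) + val(l)$. Indeed, fix $g_0$ in such a class, and put $\lambda(g) = val(l) - val(l')$ whenever $g^{l'}$ is conjugate to $g_0^l$. In case (b) we have $\lambda(u) = \lambda(u')$, and in case (c) we can arrange this by adding a constant on one class. Then $\lambda$ is constant along the chains above, so $u$ is not triadic in $H^*$. ☐

## 4. THE EXAMPLE

In the free group on $a, p, t$, put
$$a_m = t^m a t^{-m}, \qquad p_m = t^m p t^{-m}, \qquad c_m = a_{m+1} a_m a_{m+1}^{-1}, \qquad d_m = p_{m+1} p_m p_{m+1}^{-1}.$$
Consider the following relations at level $m$:
$$c_m a_m c_m^{-1} = a_m^2, \tag{1}$$
$$d_m p_m^2 d_m^{-1} = p_m^2\, a_m p_m a_m^{-1}. \tag{2}$$
Let $P$ be the group with generators $a, p, t$ and these two relations at level $0$. Let $\theta: P \to \mathbb{Z}$ be the exponent sum in $t$. Its kernel $\Pi$ is presented by the generators $a_m, p_m$ and the relations (1) and (2) at all levels. Let $D$ be the complex of this presentation of $\Pi$.

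The relator of (1) is $[c_m, a_m]a_m^{-1}$, which is perfect for $a_m$. The relator of (2) is conjugate to $(a_m p_m^{-1} a_m^{-1})[p_m^{-2}, d_m]$, which is perfect for $p_m$.

For $i \geq j$, let $N(i,j)$ be the normal closure of $\{a_i, p_j\}$ in $\Pi$.

**Lemma 7.** *The complex $D$ is aspherical, and $\nu(\Pi) = 0$. The group $N(i,j)$ is acyclic. It contains $a_m$ for $m \leq i$, and it contains $p_m$ exactly when $m \leq j$. Finally, $\nu(\Pi/N(i,j)) = i - j$.*

*Proof.* If $a_{m+1} = 1$, then (1) gives $a_m = 1$. If $p_{m+1} = 1$, then (2) gives $p_m = 1$. So $N(i,j)$ contains $a_m$ for $m \leq i$ and $p_m$ for $m \leq j$. Killing these generators makes the corresponding relations trivial. Thus $\Pi/N(i,j)$ is presented by the $a_m$ and relations (1) for $m > i$, and the $p_m$ and relations (2) for $m > j$, where $a_m$ is read as $1$ when $m \leq i$. Let $D(i,j)$ be the complex of this presentation.

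We build this group by HNN extensions, treating $c_m$ and $d_m$ as extra generators. Start with the infinite cyclic group $\langle p_{j+1} \rangle$, and perform the following steps for $m = j+1, j+2, \dots$ in turn.

1. If $m = i+1$, adjoin a free generator $a_m$. If $m > i+1$, adjoin $c_{m-1}$ conjugating $a_{m-1}$ to $a_{m-1}^2$, and then adjoin $a_m$ conjugating $a_{m-1}$ to $c_{m-1}$.
2. Adjoin $d_m$ conjugating $p_m^2$ to $p_m^2 a_m p_m a_m^{-1}$.
3. Adjoin $p_{m+1}$ conjugating $p_m$ to $d_m$.

The extensions in step 1 fall under cases (a), (b) and (c) of lemma 6, in that order, and step 3 falls under case (c). In both uses of (c), the element $u'$ is the preceding stable letter.

For $m \leq i$, step 2 conjugates $p_m^2$ to $p_m^3$. It falls under case (d), since $p_m$ is the preceding stable letter or the initial generator.

For $m > i$, step 2 falls under case (c), because $p_m^2 a_m p_m a_m^{-1}$ is hyperbolic in the preceding extension, whose stable letter is $a_m$. This is clear for $m = i+1$. For larger $m$ it follows from the normal form theorem, since $p_m \notin \langle a_{m-1} \rangle$ and $p_m^2 \notin \langle c_{m-1} \rangle$. These two facts hold because $p_m$ was adjoined after $a_{m-1}$ and before $c_{m-1}$.

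Each step is therefore an HNN extension over a trivial or infinite cyclic group. It follows that $D(i,j)$ is aspherical and that $p_m$ survives for $m > j$. It also follows that the triadic classes of the union are the distinct classes of $p_{j+1}, \dots, p_i$.

The complex $D(j,j)$ is a subcomplex of $D$, and its group is a retract of $\Pi$. These subcomplexes exhaust $D$ as $j \to -\infty$. Hence $D$ is aspherical and $\nu(\Pi) = 0$.

Finally, consider the cellular chain complex of the cover of $D$ corresponding to $N(i,j)$. By $(*)$, the killed generators and their relators span a subcomplex with zero homology. The quotient is the chain complex of the universal cover of $D(i,j)$, which is contractible. So $N(i,j)$ is acyclic. ☐

**Theorem 2.** *For each $n \geq 4$ there are closed oriented smooth aspherical $n$-manifolds $M_0, M_1, M_2, \dots$ with the following properties.*

1. *The groups $\pi_1M_k$ are pairwise non-isomorphic.*
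2. *For all $k$ and $l$, including $k = l$, there is an acyclic map $M_k \to M_l$ of degree one which is not $\pi_1$-injective.*

*Proof.* We begin with $n = 4$, and first choose $L$.

Apply lemma 4 to the relator of (1), written in letters $a, b$ standing for $a_0, a_1$, with $g = a$. This gives a handlebody $V$ with spine $K$. Apply it also to the relator of (2), written in letters $p, q, a'$ standing for $p_0, p_1, a_0$, with $g = p$. This gives a handlebody $V'$ with spine $K'$.

Join the 0-cells of $K$ and $K'$ by an edge $e$, and add a loop $t$ at the 0-cell of $K$. Base the loops of $K'$ using $e$, and attach three 2-cells which impose
$$a' = a, \qquad b = tat^{-1}, \qquad q = tpt^{-1}.$$
Let $L$ be a flag triangulation of the resulting complex. It is a union of triangles, and it contains $K$ and $K'$ as disjoint subcomplexes. It is homotopy equivalent to the presentation complex of $P$, whose infinite cyclic cover is homotopy equivalent to $D$. So $L$ is aspherical by lemma 7. Represent $\theta$ by a PL map $\vartheta$ which vanishes on $K \cup e \cup K'$.

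Form $Y$ and $M$ as in section 2, using lemma 5 to arrange that $K$ and $K'$ have neighborhoods $V$ and $V'$ in $M$. Take these so thin that their images under $(x,y) \mapsto x$ are disjoint. The flow preserves $x$, so $V_k = \Psi_{-k}(V)$ is disjoint from $V'$ for every $k \geq 0$. The loop $a$ of $V_k$ represents a conjugate in $A$ of $a_k$, and the loop $p$ of $V'$ represents $p_0$.

Let $M_k$ be obtained from $M$ by replacing $V_k$ and $V'$ with the manifolds $V^*$ and $V'^*$ of lemma 4. It is a closed PL 4-manifold, and so it is smoothable. The maps of lemma 4 extend by the identity to a map $\rho_k: M \to M_k$. This map is acyclic by excision, and we orient $M_k$ so that it has degree one.

Let $R(i,j)$ denote the normal closure of $N(i,j)$ in $A$. By van Kampen's theorem, $\rho_k$ identifies $\pi_1M_k$ with
$$G_k = A/R(k,0).$$
Since $\rho_k$ is acyclic, the universal cover of $M_k$ has the homology of the cover of $M$ corresponding to $R(k,0)$. As $M$ is aspherical, this is the homology of the group $R(k,0)$, which is acyclic by lemmas 3 and 7. Hence $M_k$ is aspherical.

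To see that (1) holds, combine lemmas 3, 6 and 7. One orbit of vertices contributes $\nu(\Pi/N(k,0)) = k$, and each of the others contributes $\nu(\Pi) = 0$. So $\nu(G_k) = k$.

To see that (2) holds, choose $j \geq 1$ with $l + j \geq k$. By lemma 7, $R(k,0) \subset R(l+j, j)$. The automorphism $g \mapsto t^{-j} g t^j$ of $A$ carries $R(l+j,j)$ onto $R(l,0)$, so it induces a surjection $\phi: G_k \to G_l$. This surjection kills $p_j$. But $p_j$ is nontrivial in $\Pi/N(k,0)$ by lemma 7, and that group embeds in $G_k$ by lemma 3. So $\phi$ is not injective.

Since $M_l$ is aspherical, $\phi$ is induced by a map $f: M_k \to M_l$, and
$$f \circ \rho_k \simeq \rho_l \circ \Psi_j.$$
The maps $\rho_k$, $\rho_l$ and $\Psi_j$ are acyclic and have degree one, so the same is true of $f$.

For $n > 4$, multiply each $M_k$ by the torus of dimension $n - 4$, and each $f$ by the identity. A triadic element of $G_k \times \mathbb{Z}^{n-4}$ has trivial second coordinate, so $\nu$ still takes the value $k$. ☐

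Taking $k = l$ gives a surjective endomorphism $\phi$ of the fundamental group of a closed aspherical manifold which is not injective on any $\phi^m(G_k)$. Thus Poincaré duality cannot replace residual finiteness in theorem 1. The bound $n \geq 4$ is sharp, since the groups of closed manifolds of lower dimension are residually finite. For $n \geq 5$, multiplying $f$ by a covering of a circle factor gives self-maps of every nonzero degree which are homotopic neither to coverings nor to homotopy equivalences.
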